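\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,enumerate}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{notation}[definition]{Notation}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\OO}{\mathcal O}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SU}{\mathrm{SU}}
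\newcommand{\UU}{\mathrm{U}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}

\title{Subgroups of bounded rank in cocompact lattices of $\SL_n(\R)$ and $\mathrm G_2(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using relations between commuting semisimple elements together with measure rigidity, we find in certain cocompact lattices a finite set whose $m$-th powers generate a subgroup of finite index for every $m$. This applies to the cocompact lattices in $\SL_n(\R)$, $n\geq3$, defined by Hermitian forms over number fields, and to all cocompact lattices in the split group $\mathrm G_2(\R)$. It gives a cocompact counterpart of a theorem of Sharma and Venkataramana. In particular, there are closed quotients of $\SL_3(\R)/\mathrm{SO}(3)$ with arbitrarily large injectivity radius and fundamental groups of bounded rank. For $n\geq4$ and for $\mathrm G_2$, a subgroup of index $i$ needs only $O(\log i/\log\log i)$ generators, which is optimal.
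\end{abstract}

\maketitle

\section{Introduction}

The \emph{rank} $d(\Gamma)$ of a group $\Gamma$ is the least size of a generating set. For a lattice in a simple Lie group, the rank is at most linear in the covolume \cite{Gel11}. In higher rank much more is expected, and for \emph{non-uniform} lattices much more is known. There, deep unipotent elements generate subgroups of finite index \cite{Tit76,Rag92,Ven94}. Lubotzky \cite{Lub86} asked how few generators a cofinal family of finite index subgroups can have, and Sharma and Venkataramana \cite{SV05} proved that every non-uniform higher rank lattice has a $3$-generated subgroup of finite index; see also \cite{SuV94,Mei17}. From this, Lubotzky and Slutsky \cite{LS22} deduced that the rank of such a lattice is at most logarithmic in its covolume.

A cocompact lattice has no nontrivial unipotent elements, and these arguments do not apply to it. Lubotzky and Slutsky name two obstacles to extending their bound: the congruence subgroup property, which is known in many cocompact cases, and the theorem of Sharma and Venkataramana, which was available only for non-uniform lattices. For cocompact lattices, sublinear growth of the rank was conjectured, and proved for right-angled lattices, by Ab\'ert, Gelander and Nikolov \cite{AGN17}. It was established by Fr\k{a}czyk, Mellick and Wilkens \cite{FMW23} and recently made quantitative by Slutsky \cite{Slu26}. These bounds are very general, but they are far from logarithmic. In this paper, we remove the second obstacle for two families of cocompact lattices, both of which include groups of real rank two.

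\subsection{Main theorems}
A finite subset $\Sigma$ of a group $\Lambda$ is called \emph{persistent} if
\[
\langle\Sigma^m\rangle:=\langle\sigma^m:\sigma\in\Sigma\rangle
\]
has finite index in $\Lambda$ for every $m\geq1$. Having a persistent subset depends only on the commensurability class of $\Lambda$. A cocompact lattice in $\SL_n(\R)$ is of \emph{unitary type} if it arises from a Hermitian form over a quadratic extension of number fields (see Section~\ref{sec:lattices}).

\begin{thmA}
Every cocompact lattice of unitary type in $\SL_3(\R)$ has a persistent subset.
\end{thmA}

Theorem A is the base case of an induction, which gives the following.

\begin{thmB}
Every cocompact lattice of unitary type in $\SL_n(\R)$, $n\geq4$, and every cocompact lattice in the split group $\mathrm G_2(\R)$, has a persistent subset.
\end{thmB}

We write $d(\widehat\Gamma)$ for the number of topological generators of the profinite completion.

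\begin{corC}
Let $\Lambda$ be a lattice as in Theorem A or B. There is a constant $k$ such that the following hold.
\begin{enumerate}[(i)]
\item Every lattice $\Gamma$ commensurable with $\Lambda$ has a $k$-generated subgroup of finite index, and $d(\widehat\Gamma)\leq d(\Gamma)\leq d(\widehat\Gamma)+k$.
\item The locally symmetric space of $\Lambda$ has a tower of closed manifold covers whose injectivity radii tend to infinity and whose fundamental groups have rank at most $k$.
\item In the cases of Theorem B, the principal congruence subgroups have bounded rank, and every subgroup $\Gamma\leq\Lambda$ of finite index $i\geq3$ satisfies
\[
d(\Gamma)=O_\Lambda\Big(\frac{\log i}{\log\log i}\Big).
\]
The same holds in the case of Theorem A if the congruence kernel is finite.
\end{enumerate}
\end{corC}

The order of growth in (iii) cannot be lowered \cite[Proposition 4.1]{LS22}. Our results are narrower than those of \cite{SV05} in two ways. The constant $k$ is ineffective and depends on the commensurability class. Also, we do not treat the lattices in $\SL_n(\R)$ whose definition requires a noncommutative division algebra.

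\subsection{Sketch of the proof of Theorem A}
To a line $v$ in a Hermitian $3$-space we attach the element $r_v$ acting by $t^2$ on $v$ and by $t^{-1}$ on $v^\perp$, where $t$ is a unit of norm one and infinite order. For three mutually orthogonal lines,
\begin{equation}\label{eq:triad}
r_v^m\,r_u^m\,r_{u'}^m=1\qquad\text{for all }m.
\end{equation}
We construct a $\Lambda$-invariant set of lines $\cZ$ that is obtained from a finite subset by repeatedly completing orthogonal pairs to orthogonal triples. By \eqref{eq:triad}, finitely many $r_v^m$ then generate a normal subgroup, which has finite index by Margulis's theorem. The completion operation is familiar from the theory of partial Boolean algebras, where Conway and Kochen observed that a finite set can have infinite closure; see \cite{Smi03}.

Finite generation of $\cZ$ is proved by descent on the norm of the projection onto $v$. The triples through $v$ correspond to geodesics in a hyperbolic plane. In the limit of large norm, a triple lowers the norm when its geodesic crosses a certain other geodesic. We therefore need enough triples to cross nearly every geodesic. Allowing denominators at split primes gives more triples. However, the denominators must not grow during the descent, so at each prime we may use only the Hecke translates along one segment of the Bruhat--Tits tree, and we cannot choose that segment.

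Section~\ref{sec:plane} shows that such translates suffice. By Lindenstrauss's theorem \cite{Lin06}, the geodesics that are never crossed have zero entropy; this step follows the scheme of \cite{EKL06}. Hecke translates of a point are well separated by the product formula, as in \cite{BL03}. Together these facts exclude an ideal triangle with three uncrossed sides. Convexity then forces the uncrossed geodesics to be closed, and the descent can avoid them.

\subsection{Sketch of the proof of Theorem B}
In both cases the stabilizer of a suitable vector is a smaller special unitary group. We show that a subgroup containing lattices in finitely many well chosen stabilizers (and, in the unitary case, one further element) is cocompact. If it were not, some orbit of null vectors would stay away from the origin. Ratner's theorem lets us shorten a shortest vector in the closure of that orbit, a contradiction. Statements of this kind go back to a question of Nori, and were proved for non-uniform lattices by Chatterji and Venkataramana \cite{CV15}.

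\subsection{Examples}
\subsubsection{Explicit lattices}
Let $F=\Q(\sqrt2)$ and $L=\Q(\sqrt[4]2)$. Then $\SU_n(\OO_L)$, taken for the standard Hermitian form, is a cocompact lattice of unitary type in $\SL_n(\R)$. One can take for $t$ a power of $3+2\sqrt2+(2+2\sqrt2)\sqrt[4]2$. The octonion algebra $(-1,-1,\sqrt2)$ over $F$ gives a cocompact lattice in $\mathrm G_2(\R)$.

\subsubsection{Higher rank is essential}
For closed hyperbolic manifolds, the rank of the fundamental group tends to infinity with the injectivity radius \cite{KW03}. Thus Corollary C(ii) fails for them.

\subsection{A reader's guide}
Section~\ref{sec:prelim} describes the lattices and states the rigidity theorems we use. Theorem A is proved in Section~\ref{sec:A}, Theorem B in Section~\ref{sec:B}, and Corollary C in Section~\ref{sec:C}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The lattices}\label{sec:lattices}
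We refer to \cite{PR94,Mor15} for arithmetic groups. Throughout, $F\subset\R$ is a totally real number field different from $\Q$. The \emph{other places} are its archimedean places different from the given one.

A quadratic extension $L=F(\sqrt\nu)\subset\R$ is \emph{admissible} if $\nu$ is negative at the other places. By Dirichlet's theorem, $L$ then contains a unit $t$ of infinite order with $t\bar t=1$. A Hermitian space $(V,h)$ over $L$ is \emph{admissible} if it is definite at the other places. We consider two cases.

\smallskip
\emph{Unitary case.} Here $V$ is admissible of dimension $n\geq3$, $\bG=\SU(V)$ and $D=L$. With $V'=V\otimes_L\R$ we have
\[
V_\R:=V\otimes_F\R=V'\oplus V'^*,\qquad h(x,x)=\phi(\xi)\quad\text{for }x=(\xi,\phi),
\]
and $\bG(\R)=\SL(V')$. A cocompact lattice in $\SL_n(\R)$ is of \emph{unitary type} if, up to an automorphism, it is commensurable with such a group $\bG(\OO_F)$.

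\smallskip
\emph{Octonion case.} Here $\bG$ is the automorphism group of an octonion algebra over $F$ that is split over $\R$ and definite at the other places. We let $V$ be its trace zero part, $h(x,x)=x^2$ and $D=F$. By the arithmeticity theorem \cite{Mar91}, every cocompact lattice in $\mathrm G_2(\R)$ is, up to conjugacy, commensurable with such a group $\bG(\OO_F)$. If $b\in V$ and $b^2>0$, then $L=F(b)$ is admissible. Moreover, $b^\perp\subset V$ is an admissible Hermitian $3$-space over $L$ with quadratic form $h$, and the stabilizer of $b$ is $\SU(b^\perp)$ \cite{Jac58}.

\smallskip
In both cases $h$ is anisotropic, and $\Lambda=\bG(\OO_F)$ is cocompact and Zariski dense in $G=\bG(\R)$.

\subsection{Projections and null vectors}
We write $P_b$ for the orthogonal projection onto the line $Db$, and $P_v$ for the projection onto a line $v$. These projections are bounded at the other places. Hence a set of them with bounded denominators has only finitely many members in each bounded subset of $\End(V_\R)$.

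A vector $x\in V_\R$ is \emph{null} if $h(x,x)=0$ and $x\neq0$. In the unitary case we also require both components to be nonzero. For self-adjoint $P$, put
\[
\ell_x(P)=h(Px,x).
\]
In the unitary case, $\ell_x(P)=\phi(P\xi)$.

\begin{lemma}\label{lem:polar}
Fix $0\neq b\in V$, with $b^2>0$ in the octonion case.
\begin{enumerate}[(i)]
\item There is a norm on self-adjoint operators with the following property. If $P_j$ are $G$-conjugates of $P_b$ and $\|P_j\|\to\infty$, then there are $g_j\in G$ and a null vector $x$ such that $P_j=g_jP_bg_j^{-1}$ and
\[
\|g_jPg_j^{-1}\|/\|P_j\|\longrightarrow|\ell_x(P)|
\]
locally uniformly in $P$.
\item For every null vector $x$ there is $Z\in\mathrm{Lie}(G)$ with $Zx=x$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the unitary case, identify $V'$ with $\R^n$ and use the Hilbert--Schmidt norm. Let $\rho_s=\mathrm{diag}(s,1,\dots,1,s^{-1})$, and let $P_0$ be the Euclidean projection onto $e_1+e_n$. Every idempotent of rank one is $\mathrm{SO}(n)$-conjugate to $\rho_sP_0\rho_s^{-1}$ for some $s\geq1$. As $s\to\infty$,
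\[
s^{-2}\|\rho_sP\rho_s^{-1}\|\longrightarrow|P_{1n}|=|\ell_{x_0}(P)|,\qquad x_0=(e_n,e_1^*).
\]

In the octonion case, the maximal compact subgroup $\mathrm{SO}(4)$ preserves a splitting $V_\R=\R^4\oplus\R^3$ into definite parts and is transitive on $S^3\times S^2$. Use the associated Hilbert--Schmidt norm. Let $\rho_s$ be the coroot of a short root of a split torus of symmetric operators. Its eigenvalues are $s^2,s,s,1,s^{-1},s^{-1},s^{-2}$. Let $f_\pm$ be eigenvectors for $s^{\pm2}$. They are null, their span meets both definite parts, and we may assume $f_++f_-\in\R^4$. Let $P_0$ be the projection onto $f_++f_-$. Every projection onto a positive line is $\mathrm{SO}(4)$-conjugate to $\rho_sP_0\rho_s^{-1}$ for some $s\geq1$. Moreover, $s^{-4}\|\rho_sP\rho_s^{-1}\|$ tends to a fixed positive multiple of $|\ell_{x_0}(P)|$, with $x_0=f_-$.

In both cases $\ell_{x_0}(P_0)\neq0$. Write $P_0=g_0P_bg_0^{-1}$. Then (i) holds with $g_j=k_j\rho_{s_j}g_0$, for suitable $k_j$ in the maximal compact subgroup, and with $x$ a multiple of $g_0^{-1}x_0$. Finally, $G$ is transitive on null rays and $x_0$ is an eigenvector of $\rho_s$ of nonzero weight. This gives (ii).
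\end{proof}

\subsection{Rigidity theorems}
\begin{theorem}[\cite{Mar91}]\label{thm:NST}
An infinite normal subgroup of a lattice in a connected simple Lie group with finite center and real rank at least two has finite index.
\end{theorem}

\begin{theorem}[\cite{Rat91}]\label{thm:Ratner}
Let $\Delta$ be a lattice in a connected Lie group, and let $U$ be a connected subgroup generated by unipotent one-parameter subgroups. Then $\overline{\Delta U}=\Delta J$ for a closed connected subgroup $J\supset U$ in which $\Delta\cap J$ is a lattice.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{Lin06}}]\label{thm:Lin}
Let $\Gamma$ be a discrete subgroup of $\SL_2(\R)\times\PGL_2(\Q_q)$ that has finite intersection with the second factor. Let $\mu$ be a probability measure on the quotient by $\Gamma$, invariant under the diagonal subgroup of $\SL_2(\R)$. Suppose that almost every ergodic component of $\mu$ has positive entropy and that $\mu$ is recurrent under $\PGL_2(\Q_q)$. Then $\mu$ is $\SL_2(\R)$-invariant.
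\end{theorem}

By Poincar\'e recurrence, the recurrence hypothesis holds whenever $\mu$ is invariant under an element generating an unbounded subgroup of $\PGL_2(\Q_q)$.

\section{Adelic approach to persistent subsets}\label{sec:A}

In this section, we prove Theorem A. Fix an admissible extension $L/F$.

\subsection{Two-dimensional case}\label{sec:plane}

\subsubsection{Frames and geodesics}
Let $W=L^2$ with the standard Hermitian form, and let $\bH$ be the adjoint group of $\UU(W)$. Then $\bH(F)=Q^\times/F^\times$, where
\[
Q=\left\{\begin{pmatrix}p&q\\-\bar q&\bar p\end{pmatrix}:p,q\in L\right\}
\]
is a quaternion division algebra over $F$. In particular, $\bH(F)$ has no nontrivial unipotent elements. The group $\bH(\R)=\PGL_2(\R)$ acts on the hyperbolic plane, whose boundary is the projective line of $W\otimes_L\R$.

A \emph{frame} is an unordered pair of orthogonal lines in $W$. We identify it with the geodesic joining them, and call such geodesics \emph{rational}. Two geodesics \emph{cross} if they meet transversally.

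\begin{notation}
Let $K=\prod K_\pp$ be the compact open subgroup of $\bH(\Af)$ in which $K_\pp$ is the image of $\UU_2(\OO_{L,\pp})$. Let $H_f$ be the open subgroup of $\bH(\Af)$ that is the product of $\bH(F)$ and the image of $\UU(W)(\Af)$.

For $y\in H_f$, let $\cC(y)$ be the set of frames that, at every prime $\pp$, are the image of the standard frame under an element of $y_\pp K_\pp$. Put $\Delta_y=\bH(F)\cap yKy^{-1}$. These are commensurable cocompact lattices in $\PGL_2(\R)$.

If $\pp$ splits in $L$, we fix a prime above it. This identifies $\bH(F_\pp)$ with $\PGL_2(F_\pp)$ and $K_\pp$ with $\PGL_2(\OO_\pp)$. Put $a_\pp=\mathrm{diag}(1,\varpi_\pp)$, with $\varpi_\pp$ a uniformizer. Let $A\subset H_f$ be the abelian group generated by all the $a_\pp$. For $E\subset A$, put
\[
\cC(y,E)=\bigcup_{a\in E}\cC(ya).
\]
A geodesic is \emph{free for $(y,E)$} if it crosses no member of $\cC(y,E)$.
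\end{notation}

Clearly $\cC(\gamma yk)=\gamma\,\cC(y)$ for $\gamma\in\bH(F)$ and $k\in K$.

\begin{lemma}\label{lem:nonempty}
The set $\cC(y)$ is an infinite, locally finite family of geodesics.
\end{lemma}

\begin{proof}
We may assume that $y$ is the image of some $\tilde y\in\UU(W)(\Af)$. The set
\[
\tilde y\cdot\prod_\pp\UU_2(\OO_{L,\pp})\cdot\mathrm{diag}(\det\tilde y^{-1},1)
\]
meets $\SU(W)(\Af)$ in a nonempty open set. By strong approximation it contains a rational element, and this element carries the standard frame into $\cC(y)$. So $\cC(y)$ is nonempty. It is infinite because it is $\Delta_y$-invariant.

The projections onto the lines of these frames have bounded denominators and are bounded at the other places. If the geodesic meets a given compact set, they are bounded at the given place as well. Only finitely many frames satisfy all these bounds.
\end{proof}

The main result of this subsection is the following. Its proof comes after three lemmas.

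\begin{theorem}\label{thm:cross}
There are a finite set $E\subset A$ and an angle $\alpha>0$ such that, for every $y\in H_f$, every geodesic that is not rational crosses at least two members of $\cC(y,E)$ at an angle at least $\alpha$.
\end{theorem}

\subsubsection{Free geodesics have zero entropy}
Since $\bH$ is anisotropic over $F$ and compact at the other places, the space
\[
X=\bH(F)\backslash\big(\PGL_2(\R)\times H_f\big)
\]
is compact, and $X/K$ is a finite union of compact quotients of $\PGL_2(\R)$. The \emph{flow} is right multiplication by $\mathrm{diag}(e^{s/2},e^{-s/2})$. Let $m(g)$ be the geodesic from $g0$ to $g\infty$, and put
\[
B_E=\{[g,y]\in X: m(g)\text{ is free for }(y,E)\}.
\]
Crossing is an open condition, so $B_E$ is closed. The set $B_A$ is invariant under the flow and under $A$.

\begin{lemma}\label{lem:entropy}
The flow has zero topological entropy on the image of $B_A$ in $X/K$.
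\end{lemma}

\begin{proof}
Choose a prime $\qq$ that splits in $L$ and has $F_\qq=\Q_q$. The space $X'=X/\prod_{\pp\neq\qq}K_\pp$ is a finite union of quotients as in Theorem~\ref{thm:Lin}. It suffices to prove the claim for the image $B'$ of $B_A$ in $X'$. Suppose that the entropy on $B'$ is positive.

Two points of $X'$ whose orbits remain sufficiently close for all time differ by a small element that commutes with the flow. Hence the time-one map is entropy expansive, and entropy is upper semicontinuous on invariant measures \cite{Bow72,Mis76}. The flow-invariant measures of maximal entropy on $B'$ therefore form a nonempty compact convex set. The element $a_\qq$ acts on this set continuously and affinely, so it fixes some measure $\mu$.

Almost every ergodic component of $\mu$ has maximal, hence positive, entropy. By Theorem~\ref{thm:Lin}, $\mu$ is $\SL_2(\R)$-invariant, so $B'$ contains a full $\SL_2(\R)$-orbit. Since $B_{\{1\}}$ is $K$-invariant and contains $B_A$, there is then a $y$ such that no geodesic crosses a member of $\cC(y)$. This contradicts Lemma~\ref{lem:nonempty}.
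\end{proof}

\subsubsection{There are no free ideal triangles}

\begin{lemma}\label{lem:triangle}
There is a finite set $E_0\subset A$ containing $1$ such that, for every $y\in H_f$, no ideal triangle has all three sides free for $(y,E_0)$.
\end{lemma}

\begin{proof}
Let $\omega\in\PGL_2(\R)$ permute $0,1,\infty$ cyclically. The triangle $g(0,1,\infty)$ has sides $m(g\omega^i)$, $i=0,1,2$. By compactness of $X$, it suffices to show that no point $z=[g,y]$ satisfies $z\omega^i\in B_A$ for all $i$. Suppose that $z$ does. Then so does $za_\pp$ for every split prime $\pp$.

Fix $\varepsilon>0$ much smaller than the injectivity radius of $X/K$. By Lemma~\ref{lem:entropy}, the image of $B_A$ is covered by $e^{o(T)}$ sets, in each of which any two orbits stay $\varepsilon$-close for $|s|\leq T$. There are $e^{T/3-o(T)}$ split primes of norm at most $e^{T/3}$. For large $T$ we can therefore find two of them, $\pp\neq\pp'$, such that for each $i$ the points $za_\pp\omega^i$ and $za_{\pp'}\omega^i$ lie in the same set of the cover.

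Thus $za_\pp K=za_{\pp'}\beta K$, where $\beta\in\PGL_2(\R)$ is close to $1$ and each $\omega^{-i}\beta\omega^i$ has off-diagonal entries $O(e^{-T})$. So $\beta$ moves each of $0,1,\infty$ by $O(e^{-T})$, and hence $\beta=1+O(e^{-T})$. By the definition of $X$, there is $\gamma\in\bH(F)$ with
\[
g^{-1}\gamma g=\beta,\qquad y^{-1}\gamma y\in a_{\pp'}Ka_\pp^{-1}.
\]

Consider $\tau=\tr(\gamma)^2/\det(\gamma)-4\in F$. Its absolute value is $O(e^{-T})$ at the given place and at most $4$ at the other places. It has at most simple poles at $\pp$ and $\pp'$, and is integral at the remaining primes. The product of its absolute values is $O(e^{-T/3})$, so $\tau=0$ for large $T$. Then $\gamma$ is unipotent, so $\gamma=1$. This gives $a_\pp\in a_{\pp'}K$, which is false.
\end{proof}

\subsubsection{Free geodesics are closed}
Let $\cF(y)$ be the set of geodesics that are free for $(y,E_0)$.

\begin{lemma}\label{lem:free}
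There are constants $R,\alpha>0$ and a finite set $\cD\subset\bH(F)$ of hyperbolic translations such that the following hold for every $y\in H_f$.
\begin{enumerate}[(i)]
\item Each member of $\cF(y)$ is the axis of an element of $\Delta_y$ that is $\bH(F)$-conjugate to a member of $\cD$.
\item Let $o$ be a point on a geodesic $m$. Suppose that, away from $o$, the geodesic $m$ crosses no member of $\cC(y,E_0)$ at an angle at least $\alpha$. Then each end of $m$ is an end of a member of $\cF(y)$ that passes within distance $R$ of $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $K'=\bigcap_{a\in E_0}aKa^{-1}$. The statements depend only on the class of $y$ in the finite set $\bH(F)\backslash H_f/K'$, so we may fix $y$. The families $\cC=\cC(y,E_0)$ and $\cF=\cF(y)$ are invariant under the cocompact lattice $\Delta=\bH(F)\cap yK'y^{-1}\subset\Delta_y$.

First, the members of $\cF$ are pairwise disjoint. Suppose that $m_1,m_2\in\cF$ cross. A member of $\cC$ strictly separating an end of $m_1$ from an end of $m_2$ would have $m_1$ and $m_2$ in opposite open half-planes, which is impossible. So the two ends of $m_1$ and one end of $m_2$ span a triangle with free sides, contrary to Lemma~\ref{lem:triangle}.

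Next, $\cF$ is locally finite. A free geodesic either belongs to $\cC$ or lies in a component of the complement of $\bigcup\cC$. These components are convex and form a locally finite family. A geodesic joining two ideal points of one component is free. By Lemma~\ref{lem:triangle}, a component has at most two ideal points, so it contains at most one geodesic.

Since $\Delta$ is cocompact, it follows that $\cF$ consists of finitely many $\Delta$-orbits and that each member is the axis of a translation in $\Delta$. This proves (i). It also follows that, for some $\varepsilon>0$, distinct members of $\cF$ are at distance more than $3\varepsilon$.

The unit tangent vectors based at distance at least $\varepsilon$ from $\bigcup\cF$ form a compact set modulo $\Delta$, and none of them is tangent to a free geodesic. So there are $R_0,\alpha>0$ such that the geodesic through any such vector crosses a member of $\cC$ at an angle at least $\alpha$, within distance $R_0$ of the base point.

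In the situation of (ii), each ray of $m$ beyond distance $R_0$ from $o$ must therefore stay within $\varepsilon$ of $\bigcup\cF$. It then stays within $\varepsilon$ of a single member, and is asymptotic to it. We may take $R=R_0+1+\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
Take $R,\alpha,\cD$ from Lemma~\ref{lem:free}. Replacing members of $\cD$ by powers, we may assume that any two with commensurable translation lengths have equal translation lengths.

For a hyperbolic element $\delta\in\bH(F)$, let $F_\delta\subset Q$ be the quadratic field generated by a lift of $\delta$. At almost every prime inert in $F_\delta$, the characteristic polynomial of the lift has irreducible reduction. So for each $\delta\in\cD$ with $F_\delta\not\cong L$, Chebotarev's theorem lets us choose a prime, split in $L$, at which $\delta$ fixes no two adjacent vertices of the Bruhat--Tits tree. Choose one more split prime $\rr$, whose norm is large in terms of $F$, $R$ and $\cD$. Let $a$ be the product of the $a_\pp$ over the set of chosen primes, and put $E=E_0\cup aE_0$.

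Suppose that $m$ crosses at most one member of $\cC(y,E)$ at an angle at least $\alpha$. We show that $m$ is rational. Let $o$ be the crossing point if there is one, and any point of $m$ otherwise. Apply Lemma~\ref{lem:free} to $y$ and to $ya$. For $i=1,2$, the $i$-th end of $m$ is fixed by elements $\delta_i\in\Delta_y$ and $\delta_i'\in\Delta_{ya}$ that are conjugate to members of $\cD$ and whose axes pass within distance $R$ of $o$.

The commutator of $\delta_i$ and $\delta_i'$ is unipotent, hence trivial, so they have the same axis. The groups $\Delta_y$ and $\Delta_{ya}$ are discrete and commensurable. So the two translation lengths are commensurable, hence equal, and $\delta_i'=\delta_i^{\pm1}$. Thus
\[
\delta_1,\delta_2\in\Delta_y\cap\Delta_{ya}.
\]
At each chosen prime, $\delta_1$ and $\delta_2$ therefore fix the same two adjacent vertices. In particular, $F_{\delta_1}\cong L$.

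The commutator of lifts of $\delta_1$ and $\delta_2$ is a well defined element of determinant one. Put $\kappa=\tr[\delta_1,\delta_2]-2$. It lies in $\OO_F$ because $\delta_1,\delta_2\in\Delta_y$. It is divisible by $\rr$, because $\delta_1$ and $\delta_2$ are simultaneously triangular modulo $\rr$. Its absolute value is at most $4$ at the other places, and is bounded in terms of $R$ and $\cD$ at the given place. By the choice of $\rr$, we get $\kappa=0$.

So the commutator is unipotent, hence trivial, and $m$ is the common axis of $\delta_1$ and $\delta_2$. Since $F_{\delta_1}\cong L$, the two eigenlines of $\delta_1$ are defined over $L$. They are orthogonal, because $\delta_1$ preserves orthogonality and $W$ is anisotropic. Thus $m$ is rational.
\end{proof}

\subsection{Three-dimensional case}

Let $V$ be an admissible Hermitian $3$-space. Multiplying $h$ by its determinant does not change $\SU(V)$. The resulting form has trivial discriminant and is positive definite at the other places. By Landherr's classification of Hermitian forms, we may thus assume that $V=L^3$ with the standard form, and that $\Lambda=\SU_3(\OO_L)$.

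\subsubsection{An invariant set of lines}
Take $E$ and $\alpha$ from Theorem~\ref{thm:cross}. Any translate of $E$ in $A$ has the same property. So we may assume that, for some finite set $S$ of split primes and some integer $e$,
\[
E\subset\Big\{\prod_{\pp\in S}a_\pp^{j_\pp}:0\leq j_\pp\leq e\Big\}.
\]

\begin{definition}
Let $\cZ$ be the set of lines $v\subset V$ such that
\begin{enumerate}[(a)]
\item for $\pp\notin S$, the completion $v_\pp$ is spanned by a member of an orthonormal basis of $\OO_{L,\pp}^3$;
\item for $\pp\in S$, the matrix $\varpi_\pp^eP_v$ is integral at $\pp$.
\end{enumerate}
A \emph{triad} is a set of three mutually orthogonal lines in $\cZ$. A subset of $\cZ$ is \emph{closed} if it contains the third member of a triad whenever it contains the other two. The \emph{closure} of a subset is the smallest closed set containing it.
\end{definition}

The set $\cZ$ contains the coordinate lines and is $\Lambda$-invariant, and its projections have bounded denominators. A line in the closure of a set lies in the closure of a finite subset.

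\begin{lemma}\label{lem:local}
For every $v\in\cZ$ there are an isometry $v^\perp\cong W$ and an element $y\in H_f$ such that every frame in $\cC(y,E)$ forms a triad with $v$.
\end{lemma}

\begin{proof}
For $0\neq w\in v$, the number $h(w,w)$ is a local norm at every place. This follows from (a) at the primes outside $S$ and from positivity at the other places, and it is automatic at split places. By the Hasse norm theorem, $v$ contains a unit vector. By Witt cancellation, $v^\perp\cong W$. We fix such an identification.

For $\pp\notin S$, choose an orthonormal basis as in (a). Let $y_\pp$ be the isometry carrying the standard basis of $W_\pp$ to the two basis vectors in $v_\pp^\perp$. It is integral for almost all $\pp$. The lines of every frame in $\cC(y,E)$ will then satisfy (a).

Now let $\pp\in S$, and write $\OO=\OO_\pp$ and $\varpi=\varpi_\pp$. At the two primes above $\pp$, an orthogonal projection is given by a matrix and its transpose. So it suffices to check (b) at the fixed prime above $\pp$. There $P_v$ is an idempotent of rank one on $F_\pp^3$. Consider the lattices
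\[
M'=\OO^3\cap\ker P_v\ \subset\ M=(1-P_v)\OO^3
\]
in $\ker P_v$. The module $M/M'$ is a quotient of $\OO^3/M'\cong\OO$, and it is killed by $\varpi^e$. So $M$ has a basis $f_1,f_2$ with $f_1,\varpi^ef_2\in M'$. Let $y_\pp\in\GL_2(F_\pp)$ carry the standard basis to $f_1,f_2$.

A frame in $\cC(y,E)$ splits one of the lattices $M_j=\OO f_1+\OO\varpi^jf_2$, $0\leq j\leq e$. If $u$ is one of its lines, then $P_uM_j\subset M_j$, and
\[
\varpi^eP_u\OO^3=\varpi^eP_uM\subset\varpi^{e-j}P_uM_j\subset\varpi^{e-j}M_j\subset M'\subset\OO^3.
\]
Thus $u$ satisfies (b).
\end{proof}

\subsubsection{Descent along a null vector}

\begin{proposition}\label{prop:descent}
For every null vector $x$, the closure of $\{w\in\cZ:|\ell_x(P_w)|<1\}$ is $\cZ$.
\end{proposition}

\begin{proof}
Write $x=(\xi,\phi)$ and $\ell(w)=\phi(P_w\xi)$. Call a line $z\subset V$ \emph{special} if $P_z\xi=0$ and $\phi P_z=0$. There is at most one special line. Indeed, suppose that $z\neq z'$ are special, and put $w=(z+z')^\perp$. Then $\xi$ spans $w\otimes_L\R$, while $\phi\neq0$ vanishes on $w^\perp$. This contradicts $\phi(\xi)=0$.

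Call $v\in\cZ$ \emph{good} if it is not orthogonal to a special line. We claim that each good $v$ with $\ell(v)\neq0$ lies in a triad $\{v,u,u'\}$ in which $u$ and $u'$ are good and
\begin{equation}\label{eq:contract}
|\ell(u)|,\ |\ell(u')|\leq\cos^2(\alpha/2)\,|\ell(v)|.
\end{equation}

Identify $v^\perp$ with $W$ and choose $y$ as in Lemma~\ref{lem:local}. Let $\xi_v=(1-P_v)\xi$, and let $\phi_v$ be the restriction of $\phi$ to $W\otimes_L\R$. Since $\phi_v(\xi_v)=-\ell(v)\neq0$, the lines $\R\xi_v$ and $\ker\phi_v$ are the ends of a geodesic $m$. If $m$ were rational, $\ker\phi_v$ would be a special line orthogonal to $v$. So $m$ is not rational. By Theorem~\ref{thm:cross}, it crosses two frames of $\cC(y,E)$ at an angle at least $\alpha$.

If a special line $z$ exists, then $z\neq v$ because $\ell(z)=0$. So exactly one line of $v^\perp$ is orthogonal to $z$, and it belongs to only one frame. Hence one of our two frames, say $\{u,u'\}$, consists of good lines.

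Choose boundary coordinates in which $u=\infty$ and $u'=0$, and let $p$ and $q$ be the coordinates of $\R\xi_v$ and $\ker\phi_v$. Then $pq<0$, and the crossing angle $\theta\in[\alpha,\pi/2]$ satisfies $\cos\theta=|p+q|/|p-q|$. Moreover,
\[
-\frac{\ell(u)}{\ell(v)}=\frac{p}{p-q},\qquad-\frac{\ell(u')}{\ell(v)}=\frac{-q}{p-q}.
\]
These two numbers are $(1\pm\cos\theta)/2$, which proves \eqref{eq:contract}.

Iterating the claim shows that every good line lies in the closure. Finally, let $v\in\cZ$ be orthogonal to the special line $z$. By Lemmas~\ref{lem:nonempty} and~\ref{lem:local}, there is a triad $\{v,u,u'\}$ that does not contain $z$. If $u\perp z$ then $u'=z$, and symmetrically. So $u$ and $u'$ are good, and $v$ lies in the closure too.
\end{proof}

\subsubsection{Finite generation}

\begin{proposition}\label{prop:fg}
The set $\cZ$ is the closure of a finite subset.
\end{proposition}

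\begin{proof}
Call $v\in\cZ$ \emph{reducible} if it lies in the closure of $\{w\in\cZ:\|P_w\|<\|P_v\|\}$. Only finitely many lines have norm below a given bound. By induction on the norm, $\cZ$ is the closure of the set of irreducible lines. Suppose that there are infinitely many irreducible lines $v_j$. Then $\|P_{v_j}\|\to\infty$.

Apply Lemma~\ref{lem:polar}(i) to the $P_{v_j}$, obtaining $g_j$ and $x$. Since $\Lambda$ is cocompact, after passing to a subsequence we can write $g_j=\lambda_jc_j$ with $\lambda_j\in\Lambda$ and $c_j\to c$. The lines $\lambda_j^{-1}v_j\in\cZ$ have bounded projections $c_jP_bc_j^{-1}$, so we may assume that they all equal one line $v$. For each $w\in\cZ$,
\[
\frac{\|P_{\lambda_jw}\|}{\|P_{v_j}\|}=\frac{\|g_jc_j^{-1}P_wc_jg_j^{-1}\|}{\|P_{v_j}\|}\longrightarrow|\ell_{cx}(P_w)|.
\]

By Proposition~\ref{prop:descent}, $v$ lies in the closure of finitely many lines $w_i$ with $|\ell_{cx}(P_{w_i})|<1$. Then $v_j$ lies in the closure of the lines $\lambda_jw_i$, and for large $j$ these all have smaller norm than $v_j$. This is a contradiction.
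\end{proof}

\begin{proof}[Proof of Theorem A]
Choose a unit $t\in\OO_L$ of infinite order with $t\bar t=1$ and $t\equiv1\pmod{\pp^e}$ for all $\pp\in S$. For $v\in\cZ$, put
\[
r_v=t^2P_v+t^{-1}(1-P_v)=t^{-1}\big(1+(t^3-1)P_v\big)\in\Lambda.
\]
Let $\cZ$ be the closure of the finite set $\cZ_0$, and let $\Sigma=\{r_v:v\in\cZ_0\}$.

Fix $m\geq1$. By \eqref{eq:triad}, the set of $v\in\cZ$ with $r_v^m\in\langle\Sigma^m\rangle$ is closed, so it is all of $\cZ$. Since $\lambda r_v\lambda^{-1}=r_{\lambda v}$, the group $\langle\Sigma^m\rangle$ is normal in $\Lambda$. It is infinite, so it has finite index by Theorem~\ref{thm:NST}.
\end{proof}

\section{Inductive approach to persistent subsets}\label{sec:B}

\subsection{Orbits of irrational vectors}

\begin{lemma}\label{lem:dense}
Let $W$ be an admissible Hermitian space of dimension $r\geq3$, and let $\Delta$ be an arithmetic subgroup of $\SU(W)(F)$. Suppose that $y\in W_\R$ satisfies $h(y,y)\neq0$, and that $y\notin(Lw)_\R$ for all $w\in W$. Then $\Delta y$ is dense in $\SL_r(\R)y$.
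\end{lemma}

\begin{proof}
Write $y=(\xi,\phi)$. Its stabilizer is $U=\SL(\ker\phi)\cong\SL_{r-1}(\R)$. Let $J$ be given by Theorem~\ref{thm:Ratner}. It suffices to show that $J=\SL_r(\R)$, so suppose that it is smaller.

As a $U$-module,
\[
\mathfrak{sl}_r=\mathfrak{sl}_{r-1}\oplus\mathfrak z\oplus\mathfrak n^+\oplus\mathfrak n^-,
\]
where $\mathfrak z$ is a line and $\mathfrak n^\pm$ are the standard module and its dual. We claim that $\mathrm{Lie}(J)$ has zero projection to $\mathfrak n^+$ or to $\mathfrak n^-$. Otherwise it contains both, or else $r=3$ and it contains the graph of an isomorphism $\mathfrak n^+\to\mathfrak n^-$. In the latter case, the bracket of two independent elements of the graph has nonzero $\mathfrak z$-component. Then $\mathrm{Lie}(J)$ contains $\mathfrak z$, and hence again both $\mathfrak n^\pm$. These generate $\mathfrak{sl}_r$, which proves the claim. So $J$ preserves $\R\xi$ or $\ker\phi$.

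Let $\mathcal A\subset\End_L(W)$ be the $L$-span of $\Delta\cap J$. This algebra is closed under adjoints, so it is semisimple because $h$ is anisotropic. By the Borel density theorem \cite[Chapter 4]{Mor15}, the Zariski closure of $\Delta\cap J$ contains the unipotent one-parameter subgroups of $J$. Thus $\mathcal A\otimes_L\R$ contains the span $\R\times M_{r-1}(\R)$ of $U$. As it is semisimple and preserves $\R\xi$ or $\ker\phi$, it equals this span.

The two factors have different dimensions, so the central idempotent of rank one lies in $\mathcal A$ and is self-adjoint. It is therefore $P_w$ for some $w\in W$. Then $y\in(Lw)_\R$, contrary to the hypothesis.
\end{proof}

\subsection{Proof of Theorem B}
We are in the unitary case with $n\geq4$, or in the octonion case. Fix $b$ as in Lemma~\ref{lem:polar}. For $w\in\Lambda b$, the stabilizer $\bG_w=\SU(w^\perp)$ is the group of an admissible Hermitian space of dimension $n-1$ or $3$, respectively. Write $G_w=\bG_w(\R)$. By Theorem A and induction on $n$, we may assume that $\Lambda\cap G_w$ has a persistent subset $\Sigma_w$.

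\subsubsection{Choice of the finite set}
Fix $0\neq Z_0\in\mathrm{Lie}(G_b)$ and a Euclidean inner product $(\cdot,\cdot)$ on $V_\R$. For $x\in V_\R$ and a real linear form $\psi$ on $V_\R$, consider the regular function
\begin{equation}\label{eq:f}
f_{x,\psi}(g)=\ell_x(gP_bg^{-1})\cdot\psi(gb)\cdot(gZ_0g^{-1}x,x)
\end{equation}
on $G$. These functions span a finite-dimensional space. Since $\Lambda$ is Zariski dense, there is a finite set $T\subset\Lambda$, containing $1$, on which no nonzero member of this space vanishes identically.

Let $\Sigma=\bigcup_{g\in T}\Sigma_{gb}$. In the unitary case, add to $\Sigma$ the element $t^{n-1}P_b+t^{-1}(1-P_b)$, where the unit $t$ has norm one and infinite order and is chosen so that this element lies in $\Lambda$.

Fix $m\geq1$ and put $\Gamma=\langle\Sigma^m\rangle$. Then $\Gamma\cap G_{gb}$ has finite index in $\Lambda\cap G_{gb}$ for every $g\in T$. Also, $\Gamma\cap C$ is cocompact in the centralizer $C$ of $P_b$ in $G$. Indeed, $C\cong\GL_{n-1}(\R)$ in the unitary case, and $G_b$ has index at most two in $C$ in the octonion case. It suffices to prove that $G/\Gamma$ is compact. Suppose that it is not.

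\subsubsection{An orbit that avoids the origin}
Take a sequence of cosets $h_j\Gamma$ leaving every compact set. Choose each representative $h_j$ so that $P_j=h_jP_bh_j^{-1}$ has minimal norm. This is possible because the $\Lambda$-conjugates of $P_b$ have bounded denominators. The conjugacy class of $P_b$ is closed and $\Gamma\cap C$ is cocompact in $C$, so $\|P_j\|\to\infty$.

Let $g_j$ and $x'$ be given by Lemma~\ref{lem:polar}(i). Then $h_j=g_jc_j$ with $c_j\in C$. After multiplying $h_j$ on the right by elements of $\Gamma\cap C$ and passing to a subsequence, we have $c_j\to c$. Put $x_0=c^{-1}x'$. For every $\gamma\in\Gamma$, minimality gives
\[
1\leq\frac{\|h_j\gamma^{-1}P_b\gamma h_j^{-1}\|}{\|P_j\|}\longrightarrow|\ell_{\gamma x_0}(P_b)|.
\]
So every $x$ in $\Omega=\overline{\Gamma x_0}$ satisfies $h(x,x)=0$ and $|\ell_x(P_b)|\geq1$, and is therefore null. From now on, let $x$ be a vector of minimal Euclidean length in $\Omega$.

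\subsubsection{Shortening the minimal vector}
Call $w\in\Lambda b$ \emph{exceptional} if $(1-P_w)x\in(Lw')_\R$ for some $w'\in w^\perp$. We claim that the exceptional vectors lie in a proper subspace of $V$.

Let $Y\subset V$ be the smallest $D$-subspace with $x\in Y_\R$. Since $x$ is null and $h$ is anisotropic, $\dim_DY\geq2$. For exceptional $w$ we have $Y\subset Dw\oplus Lw'$. In the unitary case this forces $Dw\oplus Lw'=Y$. In the octonion case, $Dw\oplus Lw'$ is the trace zero part of a quaternion division subalgebra, and that subalgebra is generated by $Y$. In both cases $Dw\oplus Lw'$ does not depend on $w$, which proves the claim.

Choose $\psi\neq0$ vanishing on all exceptional vectors. None of the three factors in \eqref{eq:f} is identically zero. The first is nonzero at $g=1$. The second is nonzero because $Gb$ spans $V_\R$. The third is nonzero by Lemma~\ref{lem:polar}(ii), because the conjugates of $Z_0$ span the simple Lie algebra of $G$. As $\bG$ is irreducible, $f_{x,\psi}\neq0$. Hence $f_{x,\psi}(g)\neq0$ for some $g\in T$.

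Put $w=gb$ and $y=(1-P_w)x$. Then $h(y,y)=-\ell_x(P_w)\neq0$, and $w$ is not exceptional. Lemma~\ref{lem:dense}, applied to $\Gamma\cap G_w$, shows that $G_wx\subset\Omega$. Since $x$ has minimal length in $\Omega$, we get $(Zx,x)=0$ for all $Z\in\mathrm{Lie}(G_w)$. Taking $Z=gZ_0g^{-1}$ contradicts $f_{x,\psi}(g)\neq0$. So $\Gamma$ is cocompact, and $\Sigma$ is persistent. \qed

\section{Ranks of finite index subgroups}\label{sec:C}

\begin{proof}[Proof of Corollary C]
Let $\Sigma$ be a persistent subset of $\Lambda$, and put $k=|\Sigma|$.

(i) For a suitable $m$, the lattice $\Gamma$ contains $\langle\Sigma^m\rangle$, necessarily with finite index. Let $\Gamma_0$ be the normal core of this subgroup in $\Gamma$. The finite group $\Gamma/\Gamma_0$ has at most $d(\widehat\Gamma)$ generators. Their lifts, together with the $k$ elements $\sigma^m$, generate $\Gamma$. The inequality $d(\widehat\Gamma)\leq d(\Gamma)$ is clear.

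(ii) The groups $\langle\Sigma^{j!}\rangle$ are nested, and they eventually lie in any given normal subgroup of finite index. For each $R$, only finitely many conjugacy classes of $\Lambda$ move some point of the symmetric space by at most $R$. By residual finiteness, $\langle\Sigma^{j!}\rangle$ avoids the nontrivial ones for large $j$.

(iii) For $\SU(V)$ with $n\geq4$ and for type $\mathrm G_2$, the congruence kernel is finite in higher rank, by theorems of Rapinchuk and Tomanov; see \cite[Section 9.5]{PR94}. Whenever it is finite, (i) gives $d(\Gamma)\leq d(\overline\Gamma)+O(1)$, where the bar denotes the congruence completion.

It remains to bound $d(\overline\Gamma)$, for which we follow \cite[Section 3]{LS22}. Passing to a commensurable lattice changes only the constants. So we may take $\Lambda$ to be a principal arithmetic group, with $\overline\Lambda=\prod_p\Lambda_p$. The closed subgroups of the groups $\Lambda_p$ need a number of generators that is bounded independently of $p$ \cite[Proposition 3.3]{LS22}.

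Away from a fixed finite set of primes, the completion of a principal congruence subgroup has a pronilpotent normal subgroup with Sylow subgroups of bounded rank. The quotient is a product of finite quasisimple groups, in which each simple quotient occurs a bounded number of times. So these completions have boundedly many generators, which proves the first assertion.

If $\Gamma$ has index $i$, then $\overline\Gamma$ contains the completed principal congruence subgroup of some level $N=O(i)$ \cite[Lemma 3.1]{LS22}. The quotient of $\overline\Gamma$ by this subgroup is a subquotient of $\prod_{p\mid N}\Lambda_p$. Its rank is therefore at most a constant times the number of primes dividing $N$, which is $O(\log i/\log\log i)$.
\end{proof}

\end{document}
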